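# Deciding which right-angled Coxeter groups are virtually right-angled Artin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the right-angled Coxeter groups that contain a right-angled Artin group with finite index, with no restriction on the defining graph. Such a subgroup exists exactly when the group acts properly on a cube complex built from separations of the graph, and this complex contains a finite convex set whose facets occur in opposite parallel pairs.

We also bound the size of the smallest such set. This gives an algorithm that decides whether a right-angled Coxeter group is virtually right-angled Artin and computes the least index. The decision problem is NP-hard.

## 1. Introduction

A finite simplicial graph $\Gamma$ defines a right-angled Artin group and a right-angled Coxeter group:

$$A_\Gamma=\langle \Gamma \mid st=ts \text{ for } s,t \text{ adjacent}\rangle,\qquad W_\Gamma=A_\Gamma/\langle\langle s^2 : s\in\Gamma\rangle\rangle .$$

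Up to finite index, the second family contains the first.

**Theorem** [DJ]. *Every right-angled Artin group embeds with finite index in a right-angled Coxeter group.*

Susse [Su] records the converse problem as a folk question.

**Question.** *For which graphs $\Gamma$ does $W_\Gamma$ have a right-angled Artin subgroup of finite index?*

Many negative answers come from coarse geometry. Behrstock [Be] found an obstruction in the Morse boundary, and Susse [Su] showed that Morse subgroups obstruct random graphs over a wide range of densities. Nguyen and Tran [NT] settled the quasi-isometric version for one-ended groups with planar triangle-free graphs. Cashen, Dani, Edletzberger and Karrer [CDEK] gave criteria in both directions for triangle-free graphs, which settle that version up to ten vertices.

On the positive side, Dani and Levcovitz [DL] characterized the finite index *visual* right-angled Artin subgroups when $\Gamma$ is triangle-free. These are the ones with a basis consisting of products $st$ of two vertices. Cashen and Edletzberger [CE] gave an efficient search for them.

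We answer the question for all graphs and all subgroups. In Section 2 we choose a *complete system of cuts* of $\Gamma$ and build from it a CAT(0) cube complex $\Sigma$ with a cocompact $W_\Gamma$-action. The hyperplanes of $\Sigma$ are labelled, co-oriented and grouped into parallel classes. A finite convex set is *balanced* if, among its bounding hyperplanes with a given class and label, as many point inward as outward.

**Theorem 3.6.** *The group $W_\Gamma$ is virtually right-angled Artin if and only if it acts properly on $\Sigma$ and $\Sigma$ contains a balanced set. In that case, the finite indices of right-angled Artin subgroups are exactly the volumes of balanced sets.*

This alone is not a decision procedure, because $\Sigma$ is usually infinite. Nor can one pass to a convenient deeper subgroup, since being right-angled Artin is not inherited by finite index subgroups (see [Jo] for a consequence). We show that balanced sets can be rebuilt with computably bounded size.

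**Theorem 3.13.** *There is an algorithm that takes a finite graph $\Gamma$ and decides whether $W_\Gamma$ is virtually right-angled Artin. If it is, the algorithm outputs a basis of a right-angled Artin subgroup of least index.*

Our bound is very large. The last result shows that no polynomial-time criterion exists unless P = NP.

**Theorem 3.14.** *Deciding whether $W_\Gamma$ is virtually right-angled Artin is NP-hard.*

Several ingredients have precedents. Huang [Hu] matched the finite index right-angled Artin subgroups of a right-angled Artin group with finite outer automorphism group to convex subcomplexes. Pairing parallel facets is a form of the canonical completion of Haglund and Wise [HW]. The complex $\Sigma$ is Davis's basic construction [Da] applied to a family of visual splittings [MT], in the spirit of the blow-ups of [CSV]. Lemma 3.2 uses Agol's exhaustion by doubling [Ag].

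## 2. Preliminaries and notation

### 2.1. Graph theory background

We identify a graph with its vertex set, and write $\operatorname{Lk}$ and $\operatorname{St}$ for links and stars. For $U\subseteq\Gamma$, let $U^\perp$ be the set of vertices adjacent to every vertex of $U$. The *factors* of $U$ are the components of its complement graph. Let $U_{\rm ess}$ be the union of the factors with at least two vertices. We call $U$ *essential* if $U=U_{\rm ess}$, and *irreducible* if in addition it has exactly one factor.

**Definition 2.1.** A *separation* $c$ is a pair of *sides* $\Gamma^+,\Gamma^-$ covering $\Gamma$, with no edge from $\Gamma^+\setminus\Gamma^-$ to $\Gamma^-\setminus\Gamma^+$. Its *separator* is $\Gamma^0=\Gamma^+\cap\Gamma^-$, and we put $L(c)=\Gamma^0_{\rm ess}$. It *splits* $U$ if $U$ lies in neither side. It is a *cut* if it splits $L(c)^\perp$.

Let $c$ be a cut, put $L=L(c)$, and let $c$ split $\{s,t\}\subseteq L^\perp$. Let $T=T(c)$ be the factor of $L^\perp$ containing $s$ and $t$. All common neighbors of $s$ and $t$ lie in $\Gamma^0$, so there are cliques $\kappa$ and $\sigma\subseteq T$ with

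$$L^\perp=T\sqcup\kappa,\qquad T^\perp=L\sqcup\kappa,\qquad \Gamma^0=T^\perp\sqcup\sigma .$$

In particular $T$ is irreducible, and $T$ and $L$ determine each other. Cuts $c,c'$ are *transverse* if $T(c)\subseteq T(c')^\perp$.

**Lemma 2.2.** *Let $c,c'$ be cuts.*

1. *If $c$ splits $T(c')$, then $T(c)\subseteq T(c')$.*
2. *If $T(c')$ lies in the separator of $c$, then $c$ and $c'$ are transverse. This holds whenever $c$ splits $T(c')^\perp$ or the separator of $c'$.*

*Proof.* In (1), the essential set $L(c')$ lies in the separator of $c$, hence in $L(c)$. So the irreducible set $T(c)$ lies in $L(c')^\perp$, hence in $T(c')$. In (2), similarly, $T(c')\subseteq L(c)$. For the last sentence, two non-adjacent vertices of either set are adjacent to all of $T(c')$. ∎

Order oriented cuts by setting $(\Gamma^+,\Gamma^-)\le(\Gamma_1^+,\Gamma_1^-)$ when $\Gamma^+\subseteq\Gamma_1^+$ and $\Gamma^-\supseteq\Gamma_1^-$. Two cuts are *nested* if they have comparable orientations. Transverse cuts are never nested.

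**Definition 2.3.** A *system* is a set $\mathcal C$ of cuts, any two of which are nested or transverse. It is *complete* if, whenever a cut $c$ of $\Gamma$ splits $\{s,t\}\subseteq T(c)$, some $c'\in\mathcal C$ with $T(c')=T(c)$ also splits $\{s,t\}$.

**Lemma 2.4.** *Every finite graph has a complete system.*

*Proof.* We use the standard uncrossing of separations, adding cuts in order of decreasing $|T|$. Call $c$ a $T$-cut if $T(c)=T$. Suppose $\{s,t\}\subseteq T$ is split by some $T$-cut, but by none chosen so far. By Lemma 2.2(1), no chosen cut splits $\{s,t\}$.

Let $c_1,c_2,\dots$ be the chosen cuts that are not transverse to $T$-cuts. If $s,t\in\Gamma_i^0$, then $T(c_i)\subseteq\{s,t\}^\perp$, contrary to Lemma 2.2(2). So we can orient $c_i$ so that $\{s,t\}$ lies in $\Gamma_i^+$ but not in $\Gamma_i^-$. Then $T^\perp\subseteq\Gamma_i^+$. Put $O_i=\Gamma\setminus\Gamma_i^+$.

Choose a $T$-cut $c$ splitting $\{s,t\}$ with smallest separator and, subject to that, splitting as few of the sets $\Gamma_i^-$ as possible. Fix $i$. By Lemma 2.2(2) we may assume $\Gamma_i^0\subseteq\Gamma^+$. Then
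$$\hat c=(\Gamma^+\cup O_i,\ \Gamma^-\setminus O_i)$$
is a $T$-cut splitting $\{s,t\}$, with separator $\Gamma^0\setminus O_i$. Hence $\Gamma^0$ misses every $O_i$.

Suppose $c$ splits $\Gamma_i^-$. The cut $\hat c$ does not. We claim that $\hat c$ splits no $\Gamma_j^-$ that $c$ leaves unsplit, contradicting the choice of $c$.

This is clear if $\Gamma_j^-\subseteq\Gamma^+$. If $\Gamma_j^-\subseteq\Gamma^-$, then $O_j$ misses $\Gamma_i^0$. So $c_i$ and $c_j$ are not transverse, and must be nested. We cannot have $\Gamma_i^-\subseteq\Gamma_j^-$, since $c$ splits $\Gamma_i^-$. We cannot have $\Gamma_j^+\subseteq\Gamma_i^-$, because of $\{s,t\}$. So $\Gamma_j^-$ lies in $\Gamma_i^+$ or in $\Gamma_i^-$, and in both cases $\hat c$ does not split it.

Thus $c$ splits no $\Gamma_i^-$, and its separator misses every $O_i$. So $c$ is nested with every $c_i$, and we add it. ∎

### 2.2. Cube complex notation and background

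We use standard facts about CAT(0) cube complexes, for which see [Sa]. Convex sets are nonempty sets of vertices.

Connected locally convex sets are convex. Finitely many pairwise intersecting convex sets have a common vertex (the Helly property), and a hyperplane crossing each of them crosses their intersection. Disjoint convex sets are separated by a hyperplane. A geodesic from a vertex to its nearest point, or *gate*, in a convex set crosses exactly the hyperplanes separating the two. If the hyperplanes form two families, and each member of one crosses each member of the other, then the complex is a product. Convex subsets of a product are products.

*Cutting along* a family of hyperplanes means deleting the dual edges. The resulting components are convex. A *facet* of a convex set $K$ is a hyperplane dual to an edge with exactly one endpoint in $K$.

### 2.3. Geometric group theory background

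Write $W=W_\Gamma$. The subgroups $W_U=\langle U\rangle$ are convex in the Cayley graph, so their cosets have the Helly property. Their conjugates are called *parabolic*. For $G=wW_Uw^{-1}$, put $G^\perp=wW_{U^\perp}w^{-1}$. We use the following facts [AM, Ba].

**(W1)** If a conjugate of $W_U$ lies in $W_{U'}$, then $U\subseteq U'$ and the conjugating element can be taken in $W_{U'}$. A parabolic subgroup $G$ has normalizer $G\times G^\perp$. Each element lies in a smallest parabolic subgroup, its *closure*.

**(W2)** If $u$ has irreducible closure $G$, then so does every nonzero power of $u$. These powers all have centralizer $\langle\hat u\rangle\times G^\perp$, for some $\hat u\in G$ of infinite order. The projections of any element $g$ to the irreducible factors of its closure are its *components*. Whatever commutes with $g$ commutes with them.

An irreducible $W_U$ is virtually cyclic only when $|U|=2$, so these facts imply:

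**(W3)** For $L$ essential, the elements that centralize a finite index subgroup of $W_L$ form the group $R_L\times W_{L^\perp}$. Here $R_L$ is generated by the products $st$ over the two-element factors $\{s,t\}$ of $L$.

For a right-angled Artin group $A$ with basis $V$ we use [Se, DK, AM]:

**(A1)** A product of nonzero powers of distinct commuting generators $v_i$ has centralizer $\bigcap A_{\operatorname{St}v_i}$. The center of $A_{\operatorname{St}v}$ is generated by the $w\in V$ with $\operatorname{St}w\supseteq\operatorname{St}v$. The statements in (W1) also hold in $A$.

**(A2)** $A$ is residually torsion-free nilpotent. Hence roots are unique, no nontrivial element is conjugate to its inverse, and every nontrivial subgroup has $H_1(\,\cdot\,;\mathbb Q)\ne0$.

We now construct $\Sigma$. Fix a complete system $\mathcal C$, and name the two sides of each cut $+$ and $-$. Let $\Omega$ be the finite CAT(0) cube complex dual to the poset of oriented cuts. A vertex of $\Omega$ is an upward closed choice of one side of each cut. The hyperplanes of $\Omega$ are the cuts, and two of them cross exactly when they are transverse.

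For $U\subseteq\Gamma$, call a side *forced* if it contains $U$ and the opposite side does not. The forced sides form an upward closed set. So the vertices choosing all of them span a nonempty convex subcomplex $\Omega_U$, crossed by exactly the cuts with no forced side. For $s\in U$, the complex $\Omega_s$ meets $\Omega_U$, and it contains $\Omega_U$ if $U$ is a clique. For $x\in\Omega$, put $J(x)=\{s: x\in\Omega_s\}$.

**Definition 2.5.** Let $\Sigma=(W\times\Omega)/\sim$, where $(w,x)\sim(w',x)$ if $w^{-1}w'\in W_{J(x)}$.

The action of $W$ on $\Sigma$ is proper exactly when every $J(x)$ is a clique.

**Lemma 2.6.** *$\Sigma$ is a CAT(0) cube complex. The hyperplanes over a cut $c$ are the translates of one hyperplane $\mathfrak h_c$ with stabilizer $W_{\Gamma^0}$. Their dual tree is the Bass–Serre tree of $W_{\Gamma^+}*_{W_{\Gamma^0}}W_{\Gamma^-}$.*

*Proof.* Attach the copies $w\Omega$ in order of the length of $w$. Each new copy is attached along the union of the $\Omega_s$ with $ws$ shorter than $w$. These $s$ form a clique, so the union is contractible. Hence $\Sigma$ is contractible.

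For a cube $Q$ of $\Omega$, put $J(Q)=\{s:Q\subseteq\Omega_s\}$. A cube of $\Sigma$ at $(1,\omega)$ is a cube $Q\ni\omega$ together with a coset of $W_{J(Q)}$ in $W_{J(\omega)}$. By convexity, $J(Q)$ is the intersection of the $J(e)$ over the edges $e$ of $Q$ at $\omega$. The Helly property for cosets now shows that links are flag simplicial complexes.

Finally, $\Omega_s$ meets the side $\pm$ of $c$ exactly when $s\in\Gamma^\pm$. This identifies the stabilizers of the hyperplane and of the adjacent complementary components. ∎

The hyperplane $w\mathfrak h_c$ has *label* $c$ and *group* $wW_{T(c)}w^{-1}$. It inherits a $W$-invariant co-orientation from $c$.

A *class* $C$ consists of all hyperplanes with a given group $G_C$. Its labels share the sets $T$ and $L$, which we denote $T(C)$ and $L(C)$. Write $D\le C$ if $G_D\le G_C$, and $D\perp C$ if $G_D\le G_C^\perp$. A class *crosses* a set, or *separates* two sets, if one of its hyperplanes does.

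**Lemma 2.7.** *Let $C$ be a class.*

1. *$\operatorname{Stab}(C)=G_C\times G_C^\perp$. The group $G_C^\perp$ preserves each hyperplane of $C$, and those with a given label form one $G_C$-orbit.*
2. *Hyperplanes of classes $C$ and $D$ cross if and only if $C\perp D$.*
3. *There is a $\operatorname{Stab}(C)$-invariant convex set $P(C)$ crossed by exactly the hyperplanes of the classes $D\le C$ and $D\perp C$. Vertices of $P(C)$ in one $W$-orbit are in one $\operatorname{Stab}(C)$-orbit.*
4. *These two families give a product decomposition $P(C)=F_C\times\Lambda_C$, and $G_C$ acts trivially on $\Lambda_C$. The edges dual to a hyperplane of $C$ form a set $e\times\Lambda_C$, with $e$ an edge of $F_C$.*

*Proof.* Part (1) follows from (W1). Crossing hyperplanes meet in a translate of $\Omega$, so their classes satisfy $C\perp D$. Conversely, if $C\perp D$, then (W1) lets us translate so that $G_C=W_{T(C)}$ and $G_D=W_{T(D)}$. Their hyperplanes through $\Omega$ cross, and applying $G_C\times G_D$ gives (2).

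For (3), let $G_C=W_T$ and $U=T\cup T^\perp$. Let $P(C)$ be the image of $W_U\times\Omega_U$. It is connected because $\Omega_U$ meets $\Omega_s$ for each $s\in U$. It is locally convex by the Helly property for cosets. By Lemma 2.2, the cuts crossing $\Omega_U$ are the $c$ with $T(c)\subseteq T$ or $T(c)\subseteq T^\perp$. With (W1) this gives (3). Part (4) follows from (1)–(3). ∎

The hyperplanes of $C$ are disjoint, so they have a dual tree $\mathcal T_C$.

**Definition 2.8.** Suppose the action is proper. For a class $C$ and a label $c$, the *charge* of a vertex $x$ is the number of edges at $x$ dual to $c$-labelled hyperplanes of $C$, signed by the side on which $x$ lies. A finite convex set $K$ is *balanced at $C$* if its total charge is zero for each label. It is *balanced* if this holds for every class.

Edges inside $K$ contribute zero. By Lemma 2.7(4), all facets in $C$ contribute the same amount up to sign. So $K$ is balanced at $C$ exactly when its facets in $C$ can be matched in pairs $f,\bar f$ that have the same label and have $K$ on opposite sides. If $K$ meets $P(C)$, this depends only on its projection to $F_C$.

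Given such a matching, choose $\gamma_f\in G_C$ with $\gamma_f\bar f=f$ and $\gamma_{\bar f}=\gamma_f^{-1}$. Then $\gamma_f^{-1}$ carries the edges leaving $K$ through $f$ bijectively to the edges entering $K$ through $\bar f$.

The *volume* of a balanced set is $|W_{J(\omega)}|$ times the number of its vertices over a vertex $\omega\in\Omega$. Proposition 3.1 shows that this does not depend on $\omega$.

## 3. Proofs of the main theorems

### Balanced sets and right-angled Artin subgroups

**Proposition 3.1.** *Suppose the action is proper and $K$ is balanced. The elements $\gamma_f$, one for each matched pair, form a basis of a right-angled Artin subgroup whose index is the volume of $K$.*

*Proof.* Let $\Delta$ have a vertex for each pair, with two pairs adjacent when their classes satisfy $C\perp D$. Name its generators $t_f=t_{\bar f}^{-1}$. Then $t_f\mapsto\gamma_f$ defines a homomorphism $\rho\colon A_\Delta\to W$.

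Build a graph on $A_\Delta\times K$. Keep the edges of each copy of $K$. For each edge $xy$ leaving $K$ through $f$, join $(a,x)$ to $(at_f,\gamma_f^{-1}y)$. The map $(a,x)\mapsto\rho(a)x$ is a connected covering of the 1-skeleton of $\Sigma$.

Consider a square with a vertex in $K$. If one of its hyperplanes is a facet $f$, then $\gamma_f$ preserves the other hyperplane. If both are facets, the corresponding generators commute. In every case the boundary of the square lifts to a loop.

Since $\Sigma$ is simply connected, the covering is an isomorphism. So $\rho$ is injective, and its image acts freely on vertices with fundamental domain $K$. ∎

For the converse, we first show that coarse separation is detected by $\mathcal C$.

**Lemma 3.2.** *Let $L$ be essential and $g\in W_{L^\perp}$. Let $\varphi\colon W\to\{0,1\}$ be constant along every Cayley graph edge outside a bounded neighborhood of $W_L$. Suppose $\varphi(g^k)\neq\varphi(g^{-k})$ for all large $k$. Then some $c\in\mathcal C$ has $L(c)=L$, and $g$ acts hyperbolically on $\mathcal T_C$, where $C$ is the class of $\mathfrak h_c$.*

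*Proof.* After conjugating in $W_{L^\perp}$, the closure of $g$ is $W_U$ with $U\subseteq L^\perp$. Suppose that

$(*)$ for every clique $\sigma\subseteq L^\perp$, the set $U\setminus\sigma$ lies in one component of $\Gamma\setminus(L\cup\sigma)$.

We derive a contradiction by doubling. For $a\notin L$, the words with an even number of $a$'s form a right-angled Coxeter group $W'$. Its graph $\Gamma'$ consists of two copies of $\Gamma\setminus a$ glued along $\operatorname{Lk}a$. We view $L$ in the first copy. Then $W'\cap W_U=W_{U'}$, where $U'=U$ if $a\notin U$, and otherwise $U'$ consists of both copies of $U\setminus a$.

*Claim.* Property $(*)$ passes to $\Gamma',L,U'$.

Let $\sigma$ be a clique of $\Gamma'$ adjacent to all of $L$. All paths below avoid $L\cup\sigma$. If $s$ is joined to $a$ in $\Gamma$, then reflecting a path shows that $s$ is joined in $\Gamma'$ to its other copy $\bar s$.

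*Case 1: some $\ell\in L$ is not adjacent to $a$.* Then $\sigma$ and $U'=U$ lie in the first copy. Take a path in $\Gamma$ between $s,t\in U\setminus\sigma$. If it uses $a$, then $s,t$ are joined to $\bar s,\bar t$. Both of these are adjacent to $\bar\ell\notin L\cup\sigma$.

*Case 2: $a\in L^\perp$.* The clique $\sigma$ lies in one copy. In the other copy, the vertices of $U\setminus a$ outside $\sigma$ are joined to each other, by $(*)$ for the clique $(\sigma\cap\operatorname{Lk}a)\cup\{a\}$. If $U\setminus\sigma$ is joined to $a$ in $\Gamma$, reflection finishes the argument. If not, then $a\notin U$, and the paths given by $(*)$ avoid $a$. This proves the claim.

Now double repeatedly, keeping the notation $W',\Gamma',U'$. At each stage $W'$ has a connected fundamental domain $Q\ni1$ in $W$, and $W_U\subseteq W_{U'}Q$. The translates adjacent to $Q$ are the $aQ$ with $a\in\Gamma'$. Doubling at $a$ replaces $Q$ by $Q\cup aQ$.

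Let $N$ be a metric neighborhood of $W_L$ containing all edges on which $\varphi$ changes. If $N\not\subseteq W_LQ$, then $N$ meets $aQ$ for some $a\notin L$, and doubling at $a$ increases $|Q\cap N|$. This number is at most $|W_L\backslash N|$, so eventually $N\subseteq W_LQ$.

Then $w\mapsto\varphi(wQ)$ is well defined on $W'\setminus W_L$ and constant along its edges. Adjacent $s,t\in\Gamma'\setminus L$ are joined there through $st$. So $(*)$ makes this function constant on $U'$, and hence on $W_{U'}\setminus\{1\}$. Thus $\varphi$ is constant on $W_U\setminus Q$, contrary to hypothesis.

So $(*)$ fails, and a cut $c$ with $L(c)=L$ splits $U$. By completeness we may take $c\in\mathcal C$. By (W1), $g$ is not conjugate into $W_{\Gamma^\pm}$, so it is hyperbolic on the tree of Lemma 2.6. It preserves $P(C)$, and the $c$-labelled hyperplanes crossing $P(C)$ belong to $C$. Hence $g$ is hyperbolic on $\mathcal T_C$. ∎

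Put $\ell(C)=|L(C)|$, and call $C$ *dihedral* if $|T(C)|=2$. Let $Z(C)$ be the group of elements that centralize a finite index subgroup of $G_C^\perp$. When $G_C=W_T$, (W3) gives $Z(C)=W_T\times R_L\times W_\kappa$.

**Lemma 3.3.** *Let $g\in Z(C)$.*

1. *The element $g$ stabilizes every class $D$ with $D\ge C$ or $D\perp C$.*
2. *If $D$ separates $x\in P(C)$ from $gx$, then $\ell(D)\ge\ell(C)$. Equality implies that $D=C$, or that $D\perp C$ and both are dihedral.*

*Proof.* If $D\ge C$, then $Z(C)\le Z(D)$. If $D\perp C$, then either $g\in G_D^\perp$, or $G_D$ is a dihedral factor of $G_C^\perp$. This proves (1).

In (2), $D$ crosses $P(C)$ and $g\notin G_D^\perp$. If $D<C$, then $L(D)\supsetneq L(C)$. If $D\perp C$, then $T(D)$ is a two-element factor of $L(C)$, and $L(D)\supseteq (L(C)\setminus T(D))\cup T(C)$. ∎

Now let $A\le W$ be a finite index right-angled Artin subgroup with basis $V$. Call a component of $v\in V$ *leading* if its centralizer in $A$ is $A_{\operatorname{St}v}$.

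Leading components exist. For suitable even $m$, the element $v^m$ is the product of the $m$-th powers of its components, and these lie in the center of $A_{\operatorname{St}v}$. One of them involves $v$, and (A1) applies.

**Lemma 3.4.** *A leading component of $v$ determines a class $C=C(v)$ such that $v\in Z(C)$ and $v$ is hyperbolic on $\mathcal T_C$. Moreover:*

1. *If $C$ is dihedral, then $\operatorname{Stab}_A(C)=A_{\operatorname{St}v}$. This group acts on $\mathcal T_C$ through a homomorphism $\tau_v$ to $\mathbb Z$, and $\tau_v(w)\neq0$ for a generator $w$ implies $\operatorname{St}w\subseteq\operatorname{St}v$.*
2. *If $C$ is not dihedral, then no $w\ne v$ has $\operatorname{St}w\subseteq\operatorname{St}v$. We have $A\cap G_C^\perp=A_{\operatorname{Lk}v}$ and $\operatorname{Stab}_A(C)=A_{\operatorname{Lk}v}\times M$, where $M=A_{(\operatorname{Lk}v)^\perp}\le Z(C)$. Elements of $M$ with nonzero exponent sum in $v$ are hyperbolic on $\mathcal T_C$.*

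*Proof.* Conjugate in $W$ so that the leading component $u$ has closure $W_U$, and put $L=(U^\perp)_{\rm ess}$. By (W2),
$$A_{\operatorname{St}v}=A\cap(\langle\hat u\rangle\times W_{U^\perp}).$$
Let $\tau=\tau_v$ be the projection to $\langle\hat u\rangle\cong\mathbb Z$. If $\tau(w)\ne0$, then a power of $\hat u$ is a component of $w$. So $\operatorname{St}w\subseteq\operatorname{St}v$.

For $a\in A$, let $\varphi(a)$ record whether $\tau$ is positive on the gate of $a$ in $A_{\operatorname{St}v}$. If $\varphi$ changes along a $w$-edge, then $\tau(w)\neq0$ and the edge is parallel to an edge of $A_{\operatorname{St}v}$. Since $\operatorname{St}w\subseteq\operatorname{St}v$, the edge lies in $A_{\operatorname{St}v}$. It is therefore boundedly close to $\ker\tau$, and so to $W_L$.

Extend $\varphi$ to $W$ using coset representatives. Lemma 3.2, applied to a power of $u$ lying in $A$, gives a class $C$ with $G_C=W_T$, $L(C)=L$ and $U\subseteq T$. As $v$ centralizes $A\cap W_L$, it lies in $Z(C)$. Its square acts on $\mathcal T_C$ as $u^2$ does, so it is hyperbolic.

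If $C$ is dihedral, then $\operatorname{Stab}_A(C)$ conjugates $u$ to $u^{\pm1}$. By (A2) the sign is always positive. This proves (1).

Suppose $w\ne v$ and $\operatorname{St}w\subseteq\operatorname{St}v$. The square of $w^{\tau(v)}v^{-\tau(w)}$ lies in $W_L$, so $A\cap W_T$ centralizes it. By (A1), $A\cap W_T\le A_{\operatorname{St}v}$, so $A\cap W_T$ centralizes $u$. By (W3), $C$ is dihedral.

Now assume $C$ is not dihedral. Then $A_{\operatorname{Lk}v}=\ker\tau=A\cap W_{U^\perp}$. This group centralizes $A\cap W_T$ by uniqueness of roots, so (W3) shows that it equals $A\cap G_C^\perp$. Therefore $\operatorname{Stab}_A(C)$ lies in its normalizer $A_{\operatorname{Lk}v}\times M$. Equality holds because $M\le Z(C)$.

Let $g\in M$ have nonzero exponent sum in $v$. Write a power of $g$ as $g_1z$, with $g_1\in A\cap W_T$ and $z\in A_{\operatorname{Lk}v}$. Then $g_1$ is hyperbolic on the tree of the HNN splitting of $A$ with stable letter $v$. It centralizes $A_{\operatorname{Lk}v}$, which is therefore the stabilizer of each edge of its axis. The two sides of such an edge define a function $\varphi$ as in Lemma 3.2. Hence $g_1$ and $g$ are hyperbolic on $\mathcal T_C$. ∎

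**Proposition 3.5.** *The group $A$ acts freely on the vertices of $\Sigma$, with a balanced fundamental domain.*

*Proof.* **Step 1: ordering the generators.** Divide $V$ into *batches*. A generator with dihedral class forms a batch by itself. The others are grouped by the $A$-orbit of their class. By Lemma 3.4(2), generators in one such batch have conjugate link subgroups, hence equal links, hence equal classes.

We first normalize the basis. Let $v_1,\dots,v_d$, with $d\ge2$, be the generators having a given star. Their classes are dihedral. The Euclidean algorithm, carried out by transvections among them, makes $\tau_{v_1}$ vanish on $v_2,\dots,v_d$. We keep the class $C(v_1)$ and repeat with $v_2,\dots,v_d$. Thus $\tau_{v_i}(v_j)=0$ for $i<j$.

Order the batches by increasing $\ell(C(v))$. Break ties by increasing $|\operatorname{St}v|$, and then compatibly with the indices above. Say that $w$ *traverses* $D$ if $D$ separates some $x\in P(C(w))$ from $wx$.

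*Claim.* No generator traverses an $A$-translate of the class of an earlier batch.

Suppose $w$ comes after $v$ and traverses $aC(v)$. By Lemma 3.3, both classes are dihedral with the same $\ell$, and $w$ stabilizes $aC(v)$. So $a^{-1}wa$ lies in $A_{\operatorname{St}v}$ and has nonzero image under $\tau_v$. Abelianizing shows that $w\in\operatorname{St}v$ and $\tau_v(w)\ne0$. Then $\operatorname{St}w\subseteq\operatorname{St}v$, and the order forces equality. This contradicts the normalization.

**Step 2: cutting down.** We process the batches in order. Let $V'$ be the set of unprocessed generators. Call the $A$-translates of classes of processed batches *used*. We maintain a convex set $K$, with stabilizer $H\le A$, such that:

- (a) the $A$-translates of $K$, called *blocks*, partition the vertices, and edges between blocks are dual to used classes;
- (b) for each class $D$, the group $\operatorname{Stab}_A(D)$ is transitive on the blocks meeting $P(D)$;
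- (c) the map $H_1(H;\mathbb Q)\to H_1(A;\mathbb Q)$ is injective, with image spanned by $V'$.

Initially $K=\Sigma$. Suppose the next batch has $k$ elements, contains $v$, and has class $C$. Choose the block $K$ to meet $P(C)$. Put $M=\langle v\rangle$ if $C$ is dihedral, and take $M$ from Lemma 3.4(2) otherwise.

The class $C$ is unused by the claim, and the classes $D<C$ are unused because they have larger $\ell$. So every hyperplane of $C$ crosses $K$. By the claim and Lemma 3.3(2), $M$ moves no vertex of $P(C)$ across a used class. So $M\le H$.

The groups $\operatorname{Stab}_H(C)$ and $M$ induce the same automorphisms of $\mathcal T_C$. In the non-dihedral case this follows from Lemma 3.4(2). In the dihedral case, the claim shows that $\tau_v$ vanishes on the generators in $V'\cap\operatorname{Lk}v$. By (c), processed generators have exponent sum zero on $H$. Hence $\tau_v(\operatorname{Stab}_H(C))=\tau_v(M)$.

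By Lemma 3.4, the quotient of $M$ by its elliptic elements maps onto $\mathbb Z^k$. So the graph $M\backslash\mathcal T_C$ has $k$ edges whose removal leaves it connected. Lift them to hyperplanes $\mathfrak h_1,\dots,\mathfrak h_k$. Cut $K$ along their $H$-translates, and subdivide the other blocks equivariantly.

The group $M$ is transitive on the components of $\mathcal T_C$ cut along $\bigcup M\mathfrak h_i$. The only $H$-translates of the $\mathfrak h_i$ that cross $P(C)$ are their $M$-translates. So if an edge dual to $\mathfrak h_i$ joins two new blocks in $K$, some $\gamma\in M$ carries one to the other. This gives (a). If the edge lies in $P(D)$, then $\gamma$ stabilizes $D$ by Lemma 3.3(1). Since $K\cap P(D)$ is connected, (b) follows.

The new cutting hyperplanes in $K$ are pairwise disjoint. Their dual tree expresses $H$ as a $k$-fold HNN extension of the stabilizer $H'$ of a new block, with stable letters conjugate to such elements $\gamma$. Each stable letter centralizes a finite index subgroup of its edge group, and so centralizes the whole edge group by (A2). Therefore
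$$H_1(H;\mathbb Q)=H_1(H';\mathbb Q)\oplus\mathbb Q^k.$$
By the claim, each remaining generator stabilizes a new block, so it is conjugate into $H'$. Counting dimensions gives (c).

**Step 3: conclusion.** When $V'$ is empty, (c) and (A2) give $H=1$. So $A$ acts freely on vertices, the action of $W$ is proper, and $K$ is finite.

By (b), $K\cap P(D)$ is either empty or a fundamental domain for $\operatorname{Stab}_A(D)$ on $P(D)$. In the second case, for each label, the positive and negative contributions to the charge both count the orbits of edges with that class and label. So $K$ is balanced. ∎

Propositions 3.1 and 3.5 prove the first main theorem.

**Theorem 3.6.** *The group $W_\Gamma$ is virtually right-angled Artin if and only if it acts properly on $\Sigma$ and $\Sigma$ contains a balanced set. In that case, the finite indices of right-angled Artin subgroups are exactly the volumes of balanced sets.* ∎

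### Small balanced sets

Until Theorem 3.13, assume that the action is proper and that a balanced set exists. *Bounded* means bounded by a number computable from $\Gamma$. Let $n=|\Gamma|$, and let $\nu$ be the largest valence in $\Sigma$.

The plan is to find a class along which a balanced set repeats itself, keep one branch of each kind, and reassemble. We shrink the branches by induction before reassembling them.

A *$C$-region* is a component of $\Sigma$ cut along $C$, that is, a vertex of $\mathcal T_C$. Its *type* is its $G_C$-orbit. The types and labels are the vertices and edges of $G_C\backslash\mathcal T_C$. This graph is a tree, since $G_C$ is generated by involutions acting without inversions.

Cut $\Sigma$ along all classes $D\ge C$. The components that meet $P(C)$ are the *$C$-sectors*. Each $C$-region contains exactly one sector, and we give the sector the same type. We regard $C$ as part of the data of the sector. The *core* of a $C$-sector $S$ is $S\cap P(C)$. Lemma 2.7(3) gives:

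$$\text{if } P(E) \text{ meets } S, \text{ and neither } E\ge C \text{ nor } E\perp C, \text{ then } P(E)\subseteq S. \tag{3.1}$$

A *base* is a convex set $\Pi$ such that, whenever $C$ crosses $\Pi$, the group $G_C$ preserves $\Pi$ and all hyperplanes of all classes $D\le C$ cross $\Pi$. The sets $\Sigma$ and $P(C)$ are bases. So are cores, by (3.1), and so are nonempty finite intersections of bases.

**Lemma 3.7.** *There is a bounded $b$ with the following property. Let $\Pi$ be $\Sigma$, some $P(C)$, or a core. Let $K$ be a finite convex set that meets $\Pi$ and is balanced at all classes crossing $\Pi$. Then each $W$-orbit of vertices that meets $\Pi$ contains at least $|K\cap\Pi|/b$ vertices of $K\cap\Pi$.*

*Proof.* Let $x,x'\in\Pi$ be adjacent. By Lemma 2.7(3), each vertex of $K\cap\Pi\cap Wx$ has an edge in $\Pi$ leading to $Wx'$. Follow that edge, and apply $\gamma_f^{-1}$ if it leaves $K$ through a facet $f$. This defines a map to $K\cap\Pi\cap Wx'$ that is at most $\nu$-to-one. There are at most $|\Omega|$ orbits and $\Pi$ is connected, so the lemma follows. ∎

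For a $C$-sector $S$ and a $D$-sector $S'$, write $S\succ S'$ if $P(D)$ meets the core of $S$ and one of the following holds:

- (i) $D<C$;
- (ii) none of $D\le C$, $D\ge C$, $D\perp C$ holds, and $S'$ differs in type from the $D$-region containing $P(C)$.

**Lemma 3.8.** *Every $\succ$-chain has at most $h=2|\mathcal C|$ terms.*

*Proof.* Let $K$ be balanced, let $K$ meet $S$, and let $S\succ S'$. By the Helly property, $K$ meets the core of $S$ whenever it meets $P(C)$; we assume that it does. By Lemma 3.7, after translating $S'$ by the stabilizer of $S$, the set $K$ meets $P(D)$. By the same lemma, $K$ then meets the cores of $D$-sectors of every type. Let $S''$ be one with the type of $S'$.

By (3.1), $P(D)\subseteq S$. No class $E\ge C$ crosses $S''$. This is clear in case (i). In case (ii), (3.1) would give $P(E)\subseteq S''$, although $P(E)$ meets $P(C)$ and $S''$ does not. Hence $S''\subseteq S$. Since $K\cap P(D)$ also meets a sector of another type, $K\cap S''\subsetneq K\cap S$.

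There are at most $h$ orbits of sectors, so a longer chain would yield an infinite one. By Lemma 3.7, we could translate it so that $K$ meets its first core. Iterating the argument would give an infinite strictly decreasing sequence of subsets of $K$. ∎

The *height* of a sector is the largest number of terms in a chain starting with it.

Let $\Pi$ be a base and $q$ a vertex. Let $\mathcal M(q,\Pi)$ be the set of maximal classes among those separating $q$ from $\Pi$. Call $q$ *$\Pi$-tight* if, for every $D\in\mathcal M(q,\Pi)$, the $D$-regions containing $q$ and $\Pi$ have different types. Equivalently, every separating class is $\le$ some class for which these types differ.

A set is $\Pi$-tight if all its vertices are. The second formulation shows that tightness persists when the base is enlarged.

**Lemma 3.9.** *Let $q$ be $\Pi$-tight, and put $\mathcal M=\mathcal M(q,\Pi)$.*

1. *If $q\notin\Pi$, then $q\in P(D)$ for some $D\in\mathcal M$.*
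2. *$|\mathcal M|\le nh$.*
3. *Suppose $\Pi$ is the core of a sector $S_0\ni q$. For each $D\in\mathcal M$, the $D$-sector containing $q$ has smaller height than $S_0$.*

*Proof.* Fix a geodesic from the gate of $q$ in $\Pi$ to $q$. For $D\in\mathcal M$, it passes through $P(D)$ and crosses no class above $D$. So $q$ lies in a $D$-sector $S_D$.

If $D,D'\in\mathcal M$ are distinct and $D\not\perp D'$, then $D$ does not cross $P(D')$ and $D'$ does not cross $P(D)$. So their edges do not interleave along the geodesic. Say that the earlier class *precedes* the later one.

Suppose the geodesic crosses a hyperplane $\mathfrak h$ after the edges of $D$, and $\mathfrak h$ does not cross $P(D)$. Its class is $\le$ some $D''\in\mathcal M$. Then $D''\ne D$ and $D''\not\perp D$, and $P(D'')$ lies in the $D$-region of $q$. So $D$ precedes $D''$. The symmetric statement holds for hyperplanes crossed before $D$.

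Applying this to separating hyperplanes gives three conclusions.

- If $D$ is the member of $\mathcal M$ crossed last, then $q\in P(D)$. This is (1).
- If $P(D)$ misses $\Pi$, then some class precedes $D$.
- If $D$ precedes $D'$ and $P(D)\cap P(D')=\emptyset$, then some $D''$ follows $D$ and precedes $D'$.

If instead $D$ precedes $D'$ and $P(D)$ meets $P(D')$, then $S_D\succ S_{D'}$, by (3.1) and tightness. So every sequence in which each class precedes the next refines to a $\succ$-chain. It follows that classes whose sectors $S_D$ have equal height are pairwise related by $\perp$. There are at most $n$ of them, which gives (2).

For (3), extend a sequence backward from $D$ until its first term $D_1$ has $P(D_1)$ meeting $\Pi$. Then $S_0\succ S_{D_1}$ by (ii). ∎

**Lemma 3.10.** *There is a bounded $b'$ with the following property. Let $K$ be finite, convex and $\Pi$-tight, and let $K$ meet $\Pi$. Suppose $K$ is balanced at all classes crossing $P(D)$, for every $D$ that separates a vertex of $K$ from $\Pi$. Then $|K|\le b'|K\cap\Pi|$.*

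*Proof.* Give $q\in K$ the weight
$$\sum_{D\in\mathcal M(q,\Pi)}(nh+1)^{|T(D)|}.$$
Weights are bounded, and they vanish exactly on $\Pi$.

Let $q\notin\Pi$, and choose $D$ as in Lemma 3.9(1). Let $R$ be the $D$-region containing $\Pi$. No class above $D$ separates $P(D)$ from $\Pi$. So, by tightness, $K\cap P(D)$ meets no other region with the type of $R$. By Lemma 3.7, at least a fraction $1/b$ of $K\cap P(D)$ lies in $R$. Since $K\cap P(D)$ is a product, the same holds for its slice through $q$ parallel to $F_D$.

Passing from $q$ to a vertex of this slice in $R$ removes $D$ from $\mathcal M$ and adds only classes below $D$. By Lemma 3.9(2), the weight drops. Each vertex lies in boundedly many sets $P(D)$. So the number of vertices of any positive weight is at most a bounded multiple of the number of vertices of smaller weight. Induction on the weight finishes the proof. ∎

Let $S_0$ be a $C_0$-sector, and call the classes $D\ge C_0$ *exempt*. An *$S_0$-piece* is a finite convex subset of $S_0$ that meets the core and is balanced at all non-exempt classes. Its *cross-section* is its projection to $\Lambda_{C_0}$. Its *width* is the size of its projection to $F_{C_0}$. It is *tight* if it is tight with respect to the core.

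We also allow $S_0=\Sigma$, with core $\Sigma$ and height $h+1$. In this case no class is exempt, every class counts as $<C_0$, and we put $F_{C_0}=\Sigma$ and take $\Lambda_{C_0}$ to be a point. The tight $\Sigma$-pieces are exactly the balanced sets.

Let $K$ be an $S_0$-piece that meets $P(C)$, where $C<C_0$. Let $\mathcal D$ be the finite set of non-exempt classes $D\ge C$ for which $P(D)$ meets $K$. A pair $(D,\alpha)$, with $D\in\mathcal D$ and $\alpha$ a type of $D$-regions, is *required* unless $D\ne C$ and $\alpha$ is the type of the region containing $P(C)$.

**Lemma 3.11.** *Suppose that for each required pair we have a piece $B_{D,\alpha}$ in a $D$-sector of type $\alpha$. Suppose its width is at most $N$ and its cross-section is the projection of $K$ to $\Lambda_D$. Then there is an $S_0$-piece $K'$ meeting $P(C)$ such that:*

1. *$K'$ is a disjoint union of $G_D$-translates of the pieces $B_{D,\alpha}$;*
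2. *$K'$ and $K$ have the same projection to $\Lambda_C$;*
3. *the projection of $K'$ to $F_C$ has size at most $\phi(N)$, where $\phi$ is computable from $\Gamma$.*

*Proof.* We use one operation. Suppose convex sets $X,Y$ have the same projection to $\Lambda_E$. Suppose they have facets in $E$ with the same label, and lie on opposite sides of these facets. Choose $g\in G_E$ taking the facet of $Y$ to that of $X$. By Lemma 2.7(4), $X\cup gY$ is connected and locally convex, hence convex. We call this *gluing*. Charges add under gluing.

For a label $c$ incident to a type $\alpha$ of $D$, let $n_c(\alpha)$ be the number of $c$-labelled facets of $B_{D,\alpha}$ in $D$. By Lemma 3.7, $1\le n_c(\alpha)\le\nu N$. Put $r=(\nu N)!$ and $m=r^{|\mathcal C|}$.

*The class $C$.* The types form a tree. So we can solve
$$m_\alpha n_c(\alpha)=m_\beta n_c(\beta)\qquad\text{for every edge } c=\alpha\beta$$
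in positive integers, starting with $m_\alpha=m$ at one type. Take $m_\alpha$ copies of $B_{C,\alpha}$ and match their facets in $C$. Choose a connected component of the matching graph, and glue along a spanning tree. The result $X$ is convex and balanced at every class $E\le C$.

Since $F_C$ is infinite, $X$ has a facet $f$ in some class $E\le C$. Glue the translates $X,\gamma_fX,\dots,\gamma_f^{m-1}X$. The union is still balanced at these classes, and now every multiplicity is divisible by $m$. All pieces added later will miss $P(C)$, so this proves (3).

*The other classes.* Treat $D\in\mathcal D\setminus\{C\}$ in order of increasing $|T(D)|$. Let $k(D)$ be the number of cuts $c\in\mathcal C$ with $T(c)\not\subseteq T(D)$. We arrange that the multiplicities at $D$ are divisible by $r^{k(D)}$.

The set built so far lies in the $D$-region containing $P(C)$. Only pieces of classes $E<D$ contribute facets in $D$, and all $G_E$-translates of a piece contribute equally. So its facet counts in $D$ are divisible by $r^{k(D)+e}$, where $e$ is the number of labels of $D$.

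Root the tree of types at the type of this region, and work outward. At an edge $c$ leading to a type $\beta$, suppose the parent side has $p$ facets labelled $c$. Glue $p/n_c(\beta)$ copies of $B_{D,\beta}$ to distinct ones among them. This cancels the charge for $c$, and costs at most one factor of $r$ in divisibility.

These gluings do not change the projection to $\Lambda_C$. Indeed, if $E\perp C$ crosses a new piece, then $E\perp D$ by (3.1), since $P(E)$ meets $P(C)$. The hyperplanes in question therefore cross the prescribed cross-section. Also, the projection to $\Lambda_C$ determines the projection to each $\Lambda_D$, so the cross-sections always match. This proves (2).

For $E\ge C$, the set $P(E)\cap P(C)$ has the form $F_C\times Y$. By (2) and the Helly property, $K'$ meets $P(E)$ exactly when $K$ does. A piece of class $D$ has zero charge at every class that is not $\ge D$. So later gluings preserve earlier cancellations, and $K'$ is balanced at all non-exempt classes. No exempt class crosses $K'$, by (3.1). Hence $K'$ is an $S_0$-piece. ∎

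**Proposition 3.12.** *There are numbers $N_1\le N_2\le\cdots$, computable from $\Gamma$, with the following property. If $S_0$ has height $k$, then every tight $S_0$-piece can be replaced by a tight $S_0$-piece with the same cross-section and width at most $N_k$.*

*Proof.* We use induction on $k$, with $N_0=1$. We repeatedly modify the piece $K$ without changing its cross-section. After $j$ rounds we have classes $C_1,\dots,C_j<C_0$, pairwise related by $\perp$, such that:

- $K$ meets the base $\Pi=\operatorname{core}(S_0)\cap P(C_1)\cap\dots\cap P(C_j)$ and is $\Pi$-tight;
- the projection of $K$ to each of $F_{C_1},\dots,F_{C_j}$ has size at most $\phi(N_{k-1})$.

The sets $T(C_i)$ are disjoint, so there are at most $n$ rounds.

Call a class crossing $\Pi$ *settled* if it is $\perp C_0$, or $\le C_i$ for some $i\ge1$. The other classes crossing $\Pi$ are $<C_0$ and $\perp C_1,\dots,C_j$. So $\Pi$ is a product of a settled factor and an unsettled factor. Let $\Pi^\circ$ be a copy of the settled factor that meets $K$. It is a base.

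If $K$ is $\Pi^\circ$-tight, then Lemma 3.10 applies, since the classes $\perp C_0$ cross $\Pi^\circ$. Writing $\lambda$ for the cross-section, we get
$$\operatorname{width}(K)\,|\lambda|\le|K|\le b'|K\cap\Pi^\circ|\le b'\,\phi(N_{k-1})^n\,|\lambda| .$$
This defines $N_k$, and we stop. Otherwise we perform another round.

**Step 1: choosing a class.** Call $C$ *repeating* if, for some $q\in K$, we have $C\in\mathcal M(q,\Pi^\circ)$ and the $C$-regions of $q$ and $\Pi^\circ$ have the same type. Such a class crosses $\Pi$, because $K$ is $\Pi$-tight. It does not cross $\Pi^\circ$, so it is unsettled. By maximality, $\Pi^\circ$ lies in a $C$-sector $R(C)$, and $q$ lies in another sector of the same type.

Among the finitely many repeating classes, choose $C$ with $R(C)$ maximal under inclusion. For each required pair $(D,\alpha)$, Lemma 3.7 gives a $D$-sector $S$ of type $\alpha$ that meets $K$. When $D=C$ we can take $S\neq R(C)$. Thus $S$ always misses $R(C)$, and it misses $P(C)$ if $D\ne C$.

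The set $K\cap S$ is an $S$-piece, with cross-section the projection of $K$ to $\Lambda_D$. To see that it is balanced, take $E\not\ge D$ with $P(E)$ meeting $K\cap S$. If $E\perp D$, then $K$ and $K\cap S$ have the same projection to $F_E$. Otherwise $P(E)\subseteq S$ by (3.1). In neither case is $E$ exempt, since exempt classes are $\ge C$ and their sets $P(E)$ meet $P(C)$.

**Step 2: these pieces are tight.** Suppose tightness of $K\cap S$ fails at $q$, for the class $E\in\mathcal M(q,\operatorname{core}S)$. Then $E$ does not cross $P(D)$, and $P(E)\subseteq S$.

Let $E'\ge E$. Either $E'>D$, or $P(E')\subseteq S$ by (3.1). In both cases $E'$ does not cross the connected set $R(C)\cup P(C)\cup P(D)$. So $\Pi^\circ$ and the core of $S$ lie in the same $E'$-region.

It follows that $E$ is repeating and $R(E)\supseteq R(C)$. The inclusion is strict, because $R(E)$ meets $P(E)\subseteq S$. This contradicts the choice of $C$.

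**Step 3: their sectors have height less than $k$.** This is clear if $S_0=\Sigma$. If $D<C_0$, then $S_0\succ S$ by (i).

Otherwise $D\ne C$. Take $q\in K\cap\operatorname{core}S$. The connected set $P(C)\cup P(D)$ contains $q$ and meets the core of $S_0$, and no class above $D$ crosses it. The class $D$ does not cross that core, and it separates $q$ from $P(C)$. So $D\in\mathcal M(q,\operatorname{core}S_0)$, and Lemma 3.9(3) applies. In particular, no round is ever needed when $k=1$.

**Step 4: reassembly.** By induction, replace each $K\cap S$ by a tight piece with the same cross-section and width at most $N_{k-1}$. Lemma 3.11 produces an $S_0$-piece $K'$.

Its projection to $\Lambda_C$ is that of $K$. So its cross-section and its projections to $F_{C_1},\dots,F_{C_j}$ are unchanged, and it meets $\Pi'=\Pi\cap P(C)$. We put $C_{j+1}=C$. It remains to show that $K'$ is $\Pi'$-tight.

Let $q\in K'$ belong to a translated piece in a $D$-sector $S$. Choose $q'\in K\cap P(C)\cap P(D)$ with the same projection to $\Lambda_D$ as $q$. A class $E$ separating $q$ from $\Pi'$ falls under one of three cases.

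*Case 1: $E$ separates $q$ from $P(D)$.* The piece is tight, so some $E'\ge E$ has different types at $q$ and $P(D)$. By (3.1), $E'$ does not cross $P(C)\cup P(D)$. So its types at $q$ and $\Pi'$ differ.

*Case 2: $E\le D$.* Then $D\ne C$, since the classes $\le C$ cross $\Pi'$. The types of $D$ at $q$ and $\Pi'$ differ, by the definition of a required pair.

*Case 3: $E\not\le D$, and $E$ separates $q'$ from $\Pi'$.* The gate of $q'$ in $\Pi$ lies in $P(C)$, so $E$ separates $q'$ from $\Pi$. Since $K$ is $\Pi$-tight, some $E'\ge E$ has different types at $q'$ and $\Pi$. This class crosses $P(C)$, so it does not separate $q$ from $P(D)$, as in Case 1. Also $E'\not\le D$. Hence $q$ and $q'$ lie in the same $E'$-region, and the types at $q$ and $\Pi'$ differ.

So $K'$ is $\Pi'$-tight, and the round is complete. ∎

**Theorem 3.13.** *There is an algorithm that takes a finite graph $\Gamma$ and decides whether $W_\Gamma$ is virtually right-angled Artin. If it is, the algorithm outputs a basis of a right-angled Artin subgroup of least index.*

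*Proof.* Find a complete system by finite search, and construct $\Omega$. If some $J(\omega)$ is not a clique, the answer is no by Theorem 3.6.

Otherwise compute $N_{h+1}$. If there is a balanced set, Proposition 3.12 with $S_0=\Sigma$ gives one with at most $N_{h+1}$ vertices. A translate of it lies in the $N_{h+1}$-neighborhood of $\Omega$. This neighborhood is finite, and it can be constructed using the word problem in $W$. Search it.

A balanced set of volume $d$ has at most $d|\Omega|$ vertices. So a second finite search finds one of least volume, and Proposition 3.1 gives the basis. ∎

### NP-hardness

**Theorem 3.14.** *Deciding whether $W_\Gamma$ is virtually right-angled Artin is NP-hard.*

*Proof.* We reduce from satisfiability. Take a formula in conjunctive normal form with at least two variables and at least two clauses, none of them empty.

Form a graph on the literals, joining distinct literals unless they are complementary. For each clause $j$, add a vertex $x_j$ adjacent to its literals. Then add a cycle with three vertices for each vertex so far, and join every third vertex of the cycle to a different old vertex. Call the result $\Delta$. Routing paths through the cycle shows that each $\Delta\setminus x_j$ is connected, and that

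$(\dagger)$ no two non-adjacent vertices of $\Delta$ are separated by their common neighbors.

Obtain $\Delta^+$ by attaching a leaf $a_j$ to each $x_j$. Let $G$ be the quotient of $A_{\Delta^+}$ by the relations $a_j^2=1$.

Following [DJ], let $\Gamma$ consist of a copy of $\Delta^+$, in which $v\in\Delta$ is renamed $s_v$, together with vertices $t_v$ for $v\in\Delta$. Join $t_v$ to every other vertex except $s_v$. Then $W_\Gamma=G\rtimes(\mathbb Z/2)^\Delta$, where $v=s_vt_v$.

*Suppose the formula is satisfiable.* Let $Q$ be the clique of true literals, and choose $v_j\in Q$ in clause $j$. Map $G$ onto $(\mathbb Z/2)^Q$ by sending $Q$ to the standard basis, the rest of $\Delta$ to zero, and $a_j$ to the image of $v_j$.

The kernel in $A_\Delta$ is obtained by repeatedly doubling along stars. It is a right-angled Artin group in which every conjugate of $x_j$ is conjugate to a basis element. The kernel in $G$ is a multiple HNN extension of it. The stable letters are conjugates of the elements $a_jv_j^{-1}$, and each centralizes its edge group, a conjugate of $\langle x_j\rangle$. So this kernel is right-angled Artin.

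*Suppose $W_\Gamma$ is virtually right-angled Artin.* We first list the cuts of $\Gamma$.

If some $t_v$ is outside the separator, then $s_v$ is the only vertex strictly on the other side. The separator is then $\operatorname{Lk}s_v$, and $T=\{s_v,t_v\}$ by $(\dagger)$.

If all the $t_v$ are in the separator, then every $s_v$ in the separator belongs to $L$. By $(\dagger)$ and the connectedness of $\Delta\setminus x_j$, the cut separates one $a_j$ from the rest along its link. In this case $T=\{a_j\}\cup\{s_u,t_u:u\in\operatorname{Lk}_\Delta x_j\}$.

So there is one cut for each vertex of $\Delta^+$. Two cuts are transverse when their vertices are adjacent, and nested otherwise. They form a complete system, and $\Sigma$ is the cubical subdivision of the standard cube complex on the Cayley graph of $G$.

Let $K$ be balanced, and put $K_0=K\cap G$. This is nonempty by Lemma 3.7, and convex in the Cayley graph. Each element of $G$ meets one half of an $a_j$-edge, while each midpoint of such an edge meets two. So balance implies that $K_0$ meets every coset of $\langle\operatorname{Lk}_{\Delta^+}x_j\rangle$ in an even number of points.

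Choose $q\in K_0$ farthest from some fixed vertex of $K_0$. All edges of $K_0$ at $q$ point toward that vertex, so their labels form a clique $Q$. By evenness and convexity, $Q$ meets $\operatorname{Lk}_{\Delta^+}x_j$ for every $j$.

Neither $a_j$ nor the cycle neighbor of $x_j$ is equal or adjacent to a neighbor of another $x_i$. So $Q$ contains a literal from every clause. It contains no complementary pair, and the formula is satisfiable. ∎

Our arguments use the inclusion $A\le W_\Gamma$, so they do not settle the related problem of Dani and Levcovitz [DL], in which the two groups need only share a finite index subgroup.

**Question 3.15.** Is it decidable whether $W_\Gamma$ is commensurable to a right-angled Artin group?

## References

- [Ag] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).
- [AM] Y. Antolín and A. Minasyan, *Tits alternatives for graph products*, J. Reine Angew. Math. 704 (2015).
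- [Ba] D. Barkauskas, *Centralizers in graph products of groups*, J. Algebra 312 (2007).
- [Be] J. Behrstock, *A counterexample to questions about boundaries, stability, and commensurability*, in Beyond Hyperbolicity, Cambridge Univ. Press, 2019.
- [CDEK] C. Cashen, P. Dani, A. Edletzberger and A. Karrer, *RAAGedy right-angled Coxeter groups*, arXiv:2506.16789.
- [CE] C. Cashen and A. Edletzberger, *Visual right-angled Artin subgroups of two-dimensional right-angled Coxeter groups*, arXiv:2405.04817.
- [CSV] R. Charney, N. Stambaugh and K. Vogtmann, *Outer space for untwisted automorphisms of right-angled Artin groups*, Geom. Topol. 21 (2017).
- [Da] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton Univ. Press, 2008.
- [DJ] M. Davis and T. Januszkiewicz, *Right-angled Artin groups are commensurable with right-angled Coxeter groups*, J. Pure Appl. Algebra 153 (2000).
- [DK] G. Duchamp and D. Krob, *The lower central series of the free partially commutative group*, Semigroup Forum 45 (1992).
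- [DL] P. Dani and I. Levcovitz, *Right-angled Artin subgroups of right-angled Coxeter and Artin groups*, arXiv:2003.05531.
- [Hu] J. Huang, *Quasi-isometric classification of right-angled Artin groups I: the finite out case*, Geom. Topol. 21 (2017).
- [HW] F. Haglund and D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).
- [Jo] O. Jones, *A virtual RAAG with no finite index normal RAAG*, arXiv:2606.12705.
- [MT] M. Mihalik and S. Tschantz, *Visual decompositions of Coxeter groups*, Groups Geom. Dyn. 3 (2009).
- [NT] H. T. Nguyen and H. C. Tran, *On the coarse geometry of certain right-angled Coxeter groups*, Algebr. Geom. Topol. 19 (2019).
- [Sa] M. Sageev, *CAT(0) cube complexes and groups*, in Geometric Group Theory, IAS/Park City Math. Ser. 21, 2014.
- [Se] H. Servatius, *Automorphisms of graph groups*, J. Algebra 126 (1989).
- [Su] T. Susse, *Morse subgroups and boundaries of random right-angled Coxeter groups*, arXiv preprint, 2021.
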